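\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\shadow}{\textsf{random shadow algorithm}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Near-optimal simplex paths in lattice polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many edges a simplex algorithm must traverse to optimize a linear function over a lattice polytope in $[0,k]^n$. The best known upper bound, for algorithms and for the diameter alike, is $O(nk)$.

Our first contribution is a randomized simplex algorithm that, for $k\ge 7^{n+1}$, traces a path of expected length $O\bigl(nk^{n/(n+1)}\sqrt{1+n\log n/\log k}\bigr)$. Our second contribution is a lattice polytope of diameter $\Omega(nk^{n/(n+1)})$ for all $n\ge2$ and $k\ge1$. The implied constants are absolute.

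Hence the worst-case diameter is $\Theta(nk^{n/(n+1)})$ when $k\le 2^{O(n)}$ and when $k\ge n^{\Omega(n)}$, and it is determined up to a factor $O(\sqrt{\log n})$ in between. In particular, it is $\Theta(k^{n/(n+1)})$ in every fixed dimension $n\ge2$, and the conjecture that it is always attained by a zonotope is false.
\end{abstract}

\section{Introduction}

A \emph{$[0,k]$-polytope} is a polytope in $\R^n$ whose vertices belong to $\{0,\dots,k\}^n$. We are given such a polytope $P=\{x\in\R^n\mid Ax\le b\}$, with $A$ and $b$ integral, a vertex $x^0$ of $P$, and a cost vector $c\in\Z^n$. The task is to solve
\begin{equation}\label{lp}
\max\{c^\top x\mid x\in P\}
\end{equation}
by walking along the edges of $P$ from $x^0$ to an optimal vertex. Following Del Pia and Michini \cite{DM22}, we call this walk a \emph{simplex path}, and we do not require the cost to increase at each step. With that requirement, exponentially many steps can be necessary already for $k=3$ \cite{Bla26}.

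Del Pia and Michini \cite{DM22} gave an algorithm whose simplex path has length $O(n^4k\log(nk))$. They gave a second one with length $O(n^2k\log(nk\alpha))$, where $\alpha$ bounds the entries of $A$. Black \cite{Bla23} later obtained length $n(k+\lfloor k/2\rfloor)$.

No algorithm can guarantee fewer steps than the largest diameter $\delta(n,k)$ of a $[0,k]$-polytope in $\R^n$. Kleinschmidt and Onn \cite{KO92} proved $\delta(n,k)\le nk$, extending a theorem of Naddef \cite{Nad89}. After the refinements in \cite{DM16,DP18}, the best general bound is $nk-\lceil 2n/3\rceil-(k-3)$ for $k\ge3$. In the plane, $\delta(2,k)=\Theta(k^{2/3})$ \cite{AZ95}, but to our knowledge no bound sublinear in $k$ was known for any $n\ge3$.

The known lower bounds come from zonotopes. They give $\delta(n,k)\ge\lfloor(k+1)n/2\rfloor$ for $k<2n$ \cite{DMO18}. For fixed $n\ge 2$ and $k\to\infty$, the largest diameter of a lattice zonotope in $[0,k]^n$ is asymptotic to $c(n)k^{n/(n+1)}$, where $c(n)$ is bounded \cite{DPS20}. Deza, Manoussakis and Onn \cite{DMO18} conjectured that $\delta(n,k)$ is always attained by a lattice zonotope.

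Is $nk$ the right length for a simplex path? We show that it is, up to a constant factor, as long as $k$ is at most exponential in $n$. For larger $k$ it is not, and we give a simplex algorithm that saves a factor of about $k^{1/(n+1)}$. This saving is best possible.

\section{Overview of the results and related work}

Throughout the paper $n\ge2$, all implied constants are absolute, and
\[
\lambda:=k^{1/(n+1)},\qquad\text{so that}\qquad k^{n/(n+1)}=\lambda^n=k/\lambda .
\]

Our \shadow\ walks from $x^0$ to the maximizer of a random cost vector, and from there to an optimal vertex. On each of these two legs no edge direction is repeated, so few edges are short. The work lies in bounding the number of long edges independently of $c$ and $A$.

\begin{theorem}\label{th1}
If $k\ge7^{n+1}$, the \shadow\ generates a simplex path of expected length
\[
O\left(nk^{n/(n+1)}\sqrt{1+\frac{n\log n}{\log k}}\right).
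\]
\end{theorem}

Each vertex of the path can be computed with a number of operations polynomial in the size of $A$ and in $\log k$ (Remark~\ref{rem}). When $k<7^{n+1}$ we have $\lambda<7$, and Black's path already has length $O(nk^{n/(n+1)})$.

Next, we give a lower bound that applies to every simplex algorithm.

\begin{theorem}\label{th2}
For all $n\ge2$ and $k\ge1$, there is a $[0,k]$-polytope in $\R^n$ of diameter $\Omega(nk^{n/(n+1)})$.
\end{theorem}

The polytope is a Minkowski sum of $\Theta(k/\lambda)$ random polytopes, each made of $\Theta(n)$ parallel layers. We show that any path between two suitable vertices must take a constant fraction of the summands through $\Omega(n)$ changes of layer, and that each edge accounts for at most one change.

The two theorems and the bound $\delta(n,k)\le nk$ give the following.

\begin{corollary}\label{cor1}
For every constant $C\ge1$, we have $\delta(n,k)=\Theta(nk^{n/(n+1)})$ whenever $k\le C^n$ or $k\ge n^{n/C}$, with implied constants that depend only on $C$. For all $n\ge2$ and $k\ge1$, the ratio $\delta(n,k)/(nk^{n/(n+1)})$ lies between $\Omega(1)$ and $O(\sqrt{\log n})$.
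\end{corollary}

Theorem~\ref{th2} also disproves the conjecture that zonotopes are extremal.

\begin{corollary}\label{cor2}
If $k\ge 9^{n+1}$, then $\delta(n,k)$ is at least $\Omega(n)$ times the diameter of every lattice zonotope in $[0,k]^n$.
\end{corollary}

\begin{proof}
The diameter of a zonotope is the number of its pairwise non-parallel generators, and their $1$-norms sum to at most $nk$. For $r\ge1$, a volume comparison shows that at most $(2e(r+\frac12))^n\le(9r)^n$ integer vectors have $1$-norm at most $rn$. With $r=\lambda/9$, the number of generators is at most $\lambda^n+9k/\lambda=10k^{n/(n+1)}$.
\end{proof}

Two questions remain open. We do not know whether the square root in Theorem~\ref{th1} can be removed; it matters only for $2^{\omega(n)}\le k\le n^{o(n)}$. Moreover, the constant in Theorem~\ref{th2} is too small to decide the inequality $\delta(n,k)\le\lfloor(k+1)n/2\rfloor$, which is also conjectured in \cite{DMO18}.

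\smallskip
We now compare our methods with earlier work. The pivoting rule is the shadow vertex rule \cite{GS55,Bor87}, which Black \cite{Bla23} applied to lattice polytopes with deterministic auxiliary costs. Joining two vertices through randomly perturbed costs is the approach of Dadush and H\"ahnle \cite{DH16}. Bounding the size of a shadow through edge lengths goes back to Kelner and Spielman \cite{KS06}. In this way Black and Criado \cite{BC24} showed that a uniformly random shadow of a $[0,k]$-polytope has $O(nk)$ vertices in expectation. Setting aside the steps that make large progress is also a feature of \cite{BBHK25}, and counting distinct short lattice vectors is the classical argument for polygons. Our Lemma~\ref{shells} refines a lemma of Goemans on geometrically decreasing inner products (see \cite{Rad98}).

For the lower bound, we note that Black \cite{Bla26} uses a Minkowski sum with a thin normal cone to force long monotone paths. A path that need not be monotone can leave such a cone, so we need an argument that covers all cost vectors. It uses expander codes \cite{SS96}, and tail estimates in the spirit of the local Chernoff inequalities of \cite{KK19}.

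\section{The random shadow algorithm}

Given $g,c\in\R^n$, let $\Pi(g,c)$ be the sequence of vertices that uniquely maximize $(g+tc)^\top x$ over $P$ as $t$ grows from $0$ to $\infty$.

\medskip
\noindent\fbox{\parbox{0.97\linewidth}{
\textsf{Random shadow algorithm}\\[2pt]
\textbf{Input:} A $[0,k]$-polytope $P$, a cost vector $c\in\Z^n$, and a vertex $x^0$ of $P$.\\
\textbf{Output:} A vertex of $P$ that solves \eqref{lp}.\\[2pt]
1. Let $c^0$ be the sum of the rows of $A$ that are active at $x^0$.\\
2. Draw $g$ uniformly at random from $[-1,1]^n$.\\
3. Trace $\Pi(g,c^0)$ backwards, then trace $\Pi(g,c)$, and return its last vertex.}}

\subsection{Correctness}

We use the same letter $e$ for an edge of $P$ and for the difference of its endpoints, with the sign chosen so that $c^\top e\ge0$. The normal cone of $e$ is denoted by $N_e$.

\begin{lemma}\label{generic}
With probability one, $\Pi(g,c)$ is a path along the edges of $P$ from the unique maximizer of $g^\top x$ to a maximizer of $c^\top x$. Each of its edges $e$ satisfies $c^\top e>0$ and is traversed at time $t_e=-g^\top e/c^\top e>0$. No two of its edges are parallel.
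\end{lemma}

\begin{proof}
Almost surely, $g$ is orthogonal to no nonzero integer vector, and the line $g+\R c$ misses the normal cones of dimension at most $n-2$. Then the optimal face for $g+tc$ is always a vertex or an edge. It can be the edge $e$ only if $c^\top e\ne0$ and $t=t_e$, and at that time the maximizer moves to the endpoint of larger cost. Parallel edges would be optimal at the same time, which is impossible. For large $t$ the maximizer is optimal for $c$.
\end{proof}

Since $x^0$ is the unique maximizer of ${c^0}^\top x$, the path $\Pi(g,c^0)$ ends at $x^0$. Thus the algorithm is correct, and it suffices to bound the expected length of $\Pi(g,c)$ for an arbitrary $c$.

\subsection{Length of simplex path}

For $i\in\Z$, the \emph{shell} $i$ is the set $\{e\in\Z^n\mid 2^i\le c^\top e<2^{i+1}\}$. We first show that each shell contributes few long edges along which $g^\top x$ changes little.

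\begin{lemma}\label{flat}
Let $r,y>0$ and $i\in\Z$. The expected number of edges $e$ of $\Pi(g,c)$ in shell $i$ with $\|e\|_2\ge r\sqrt n$ and $|g^\top e|\le y$ is at most $yk/r^2$.
\end{lemma}

\begin{proof}
For each edge $e$ of $P$, define
\[
\rho_e(t):=\frac{\vol_{n-1}\bigl(N_e\cap(tc+[-1,1]^n)\bigr)}{2^n\|e\|_2}.
\]
If $c^\top e>0$, the map $(z,t)\mapsto z-tc$ on $N_e\times\R$ is injective with Jacobian $c^\top e/\|e\|_2$. Hence $e$ is traversed by time $\tau$ with probability $c^\top e\int_0^\tau\rho_e(t)\,dt$.

Fix $t$ and a coordinate $j$. The projection of $N_e\cap(tc+[-1,1]^n)$ along the $j$th axis has volume $2^n|e_j|\rho_e(t)$. When the cost vector moves along a line parallel to this axis, the $j$th coordinate of the maximizer is monotone. So, for almost every such line, the numbers $|e_j|$ over the cones $N_e$ that it crosses sum to at most $k$. Integrating over the lines that meet the cube gives $2^n\sum_ee_j^2\rho_e(t)\le2^{n-1}k$. Summing over $j$, we obtain
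\[
\sum_e\|e\|_2^2\,\rho_e(t)\le nk/2 .
\]
The edges in the statement have $t_e\le y2^{-i}$ and $c^\top e<2^{i+1}$. Their expected number is therefore at most $y2^{-i}\cdot2^{i+1}\cdot k/(2r^2)=yk/r^2$.
\end{proof}

Let $\B(r):=\{e\in\Z^n\mid\|e\|_2\le r\sqrt n\}$. Placing a unit cube around each point gives
\begin{equation}\label{ball}
|\B(r)|\le\bigl(\sqrt{2\pi e}\,(r+\tfrac12)\bigr)^n\le(7r)^n\qquad\text{for }r\ge1 .
\end{equation}
Next, we show that few shells contain many short vectors.

\begin{lemma}\label{shells}
Let $r\ge2$ and $\Delta\ge n$. The number of shells that contain at least $(7r)^n2^{-\Delta}$ vectors of $\B(r)$ is $O(\Delta(1+\log\Delta/\log r))$.
\end{lemma}

\begin{proof}
Let $s$ be the number of these shells, and assume $s\ge2$. Let $q:=\min\{\lfloor r\rfloor,s\}$, and let $h$ be the least integer with $q^h\ge s$. Then $q^h\le s^2$ and $1\le h\le1+2\log s/\log r$.

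Let $i_0$ be the lowest of the $s$ shells, and let $V$ be its intersection with $\B(r)$. By \eqref{ball}, each residue class modulo $q$ contains at most $|\B(2r/q)|\le(14r/q)^n$ vectors of $V$. So there is a set $V'\subseteq V$ of at least $(q/2)^n2^{-\Delta}$ vectors with distinct residues. The sums
\begin{equation}\label{digits}
v_0+qv_1+\dots+q^hv_h\qquad(v_0,\dots,v_{h-1}\in V',\ v_h\in V)
\end{equation}
are distinct and lie in $\B(2q^hr)$. Their costs lie in $(0,\eta)$, where $\eta:=4s^22^{i_0}$.

Discard the shells $i$ with $2^i<\eta$, and take one vector of $\B(r)$ from every second remaining shell. This yields $s'\ge(s-2\log_2s-3)/2$ vectors. Each has cost at least $\eta$ and at least twice the cost of the previous one. Hence the costs of any two of their $2^{s'}$ subset sums differ by at least $\eta$.

Adding these subset sums to the vectors \eqref{digits} thus produces distinct vectors, which lie in $\B(3q^hr)$ because $s'\le q^h$. By \eqref{ball},
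\[
2^{s'}\cdot\bigl((q/2)^n2^{-\Delta}\bigr)^h\cdot(7r)^n2^{-\Delta}\le(21q^hr)^n .
\]
This gives $s'\le2n+h(n+\Delta)+\Delta\le5h\Delta$, and so $s\le10h\Delta+2\log_2s+3$. As $h=O(\log s)$, we first get $\log s=O(\log\Delta)$. The bound on $h$ then proves the lemma.
\end{proof}

We can now bound the length of the path.

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $\Lambda:=1+\log n/\log\lambda$ and $\theta:=\Lambda^{-1/2}$. We show that $\Pi(g,c)$ has expected length $O(n\lambda^n\sqrt\Lambda)$.

Along the path, $g^\top x$ decreases, and its total decrease is at most $nk$. So at most $nk/(\theta\lambda)=n\lambda^n\sqrt\Lambda$ edges have $|g^\top e|>\theta\lambda$. We call the other edges \emph{flat}.

Let $r_j:=2^j\lambda/7$, and note that $r_0\ge1$. By Lemma~\ref{generic} the edge vectors of the path are distinct, so by \eqref{ball} at most $\lambda^n$ of them lie in $\B(r_0)$.

For $j\ge1$, let $n_{ij}$ be the number of vectors of $\B(r_j)$ in shell $i$, and let $T_j:=\theta\lambda^n4^{-j}$. By Lemma~\ref{flat}, the expected number of flat edges in shell $i$ that lie in $\B(r_j)\setminus\B(r_{j-1})$ is at most $\min\{n_{ij},196T_j\}$. Moreover,
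\[
\sum_i\min\{n_{ij},T_j\}\le\sum_{u\ge0}2^{-u}T_j\cdot\bigl|\{i\mid n_{ij}\ge2^{-u-1}T_j\}\bigr| .
\]
Since $(7r_j)^n=2^{jn}\lambda^n$ and $\theta\ge2^{-n}$, we have $2^{-u-1}T_j\ge(7r_j)^n2^{-\Delta}$ for $\Delta:=5n(j+u)$. We also have $r_j\ge\max\{2,\lambda^{1/3}\}$. By Lemma~\ref{shells}, the cardinality above is $O(n\Lambda(j+u)^2)$. Summing over $u$ and $j$, the expected number of flat edges outside $\B(r_0)$ is $O(n\Lambda\theta\lambda^n)=O(n\lambda^n\sqrt\Lambda)$.
\end{proof}

\subsection{Complexity}

\begin{remark}\label{rem}
The \shadow\ can be implemented with $O(n^2\log k)$ random bits, so that the number of operations per vertex is polynomial in the size of $A$ and in $\log k$.
\end{remark}

\begin{proof}
As in \cite{DM22}, we first apply the algorithm of Frank and Tardos \cite{FT87}. It replaces $c$ by an integer vector of size polynomial in $n$ and $\log k$, and preserves the sign of $c^\top z$ for all $z\in\Z^n$ with $\|z\|_1\le nk$. The optimal vertices do not change.

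The path depends only on the signs of $g^\top e$ and of $(g^\top e)(w^\top e')-(g^\top e')(w^\top e)$, for $e,e'\in\{-k,\dots,k\}^n$ and $w\in\{c^0,c\}$. These are $k^{O(n)}$ linear forms in $g$. Rounding each coordinate of $g$ to $\beta$ bits changes the sign of a given form with probability $O(n2^{-\beta})$. For a suitable $\beta=O(n\log k)$, no sign changes except with probability $(k+1)^{-n}$. If the rounded vector ever exposes a face of dimension two or more, we finish with arbitrary $c$-improving steps. The path always has at most $3(k+1)^n$ edges, so rounding adds $O(1)$ to its expected length.

At a vertex $x$ of $\Pi(g,c)$, the next breakpoint is the largest $t$ for which $g+tc$ lies in the cone generated by the rows active at $x$. The next vertex maximizes $c^\top x$ over the face exposed by $g+tc$. Both are found by linear programs, and the backward leg is symmetric. Tardos' algorithm \cite{Tar86} solves these programs with a number of operations polynomial in the size of their constraint matrices.
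\end{proof}

\section{The lower bound}

Until the last step of the proof of Theorem~\ref{th2}, we assume that $n$ exceeds a large constant. We fix a sufficiently small absolute constant $\varepsilon>0$, and choose
\begin{itemize}
\item a power of two $\ell$ with $\varepsilon n/2<\ell\le\varepsilon n$, and $R:=32\ell$;
\item a prime $U$ with $2^\ell<U<2^{\ell+1}$;
\item an even integer $L$ larger than a suitable constant; later $L$ will be of order $\lambda$.
\end{itemize}
The letter $C$ denotes constants that may change from line to line. They may depend on $\varepsilon$ from Lemma~\ref{tails} on, but never on $n$, $L$ or the cost vector. For a vector $f$, we write $f_{(r)}$ for the $r$th largest absolute value of its entries.

The layers of our summands will lie in parallel hyperplanes $a^\top x=z_j$, where $z_j$ doubles from one layer to the next. Within its hyperplane, each layer is somewhat larger than the previous one. For any cost vector, the gain from moving up one layer is then nonincreasing up to constant factors, while the possible loss grows geometrically. This fixes the optimal layer up to an additive constant, provided that the random fluctuations are at most of the order of the gain. Most of the proof is devoted to this last point.

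\subsection{The direction of the layers}

We begin with a sparse matrix that detects every steep drop in the sorted entries of a vector.

\begin{lemma}\label{matrix}
There is a $0/1$ matrix $W$ with $n$ columns, between $R$ and $n/4$ rows, and at most $32$ ones per column, such that
\[
f_{(r)}\le(Wf)_{(r)}+256f_{(2r)}\qquad\text{for all $f\in\R^n$ and $1\le r\le R/2$.}
\]
\end{lemma}

\begin{proof}
Let each column pick $32$ of $\lfloor n/8\rfloor$ rows, independently and uniformly, and put ones there. A set of $s$ columns meets fewer than $28s$ rows only if at least $4s$ of its picks repeat an earlier pick. This has probability at most $2^{32s}(300s/n)^{4s}$. For small $\varepsilon$ we have $\sum_{s=1}^R\binom ns2^{32s}(300s/n)^{4s}<1$. So we may assume that any $s\le R$ columns meet at least $28s$ rows. Now split each row into rows with at most $256$ ones. This adds at most $n/8$ rows and preserves the property.

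Consider the columns of the $2r$ entries of $f$ of largest absolute value. They contain at most $64r$ ones and meet at least $56r$ rows, so at least $48r$ rows meet exactly one of them. For at least $16r$ of these rows $w$, that column is among the first $r$. Each such row has $|w^\top f|\ge f_{(r)}-256f_{(2r)}$.
\end{proof}

The normal vector $a$ of the layers is a codeword for $W$.

\begin{lemma}\label{vector}
There is $a\in\{1,\dots,U\}^n$ such that $Wa\equiv0\pmod U$, $a_p=U$ for all $p\le n/4$, and for each integer $\xi\not\equiv0\pmod U$ at least $n/8$ indices $i$ satisfy $\dist(\xi a_i/U,\Z)\ge1/4$.
\end{lemma}

\begin{proof}
The first two conditions define a subspace of $\mathbb F_U^n$ of dimension at least $n/2$. A uniformly random element of it has at least $n/2$ coordinates that are independent and uniform. For fixed $\xi$, each of them satisfies the last inequality with probability at least $2/5$. By Hoeffding's inequality, fewer than $n/8$ do so with probability at most $e^{-n/50}$. Finally, $Ue^{-n/50}<1$.
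\end{proof}

We now show that the residue of $a^\top X$ has little influence on any other linear function of a random binary vector $X$, even far out in its tails. We use the Berry--Esseen theorem in the following form \cite{She10}. If a sum of independent variables, each within $1$ of its mean, has standard deviation $\sigma>0$, then its distribution function is within $1/\sigma$ of the normal one with the same mean and variance.

\begin{lemma}\label{bits}
Let $T\subseteq\{1,\dots,n\}$ with $|T|\ge n-R$, and let $X$ be uniform on $\{0,1\}^T$. Let $F:=\sum_{i\in T}f_iX_i$ with $|f_i|\le1$, and let $Z:=\sum_{i\in T}a_iX_i\bmod U$. For all $x\in\R$ and all residues $z,z'$,
\[
\Pr(|F-x|\le1,\ Z=z)\le C\Pr(|F-x|\le C,\ Z=z')+e^{-n/200}.
\]
\end{lemma}

\begin{proof}
Replacing each $X_i$ by $1-X_i$ if needed, we assume $x\ge\E F$. We also assume that the event on the left is nonempty. Let $K$ be a large constant, and let $x':=\max\{\E F,\,x-1-K\}$. There is $\beta\ge0$ such that $F$ has mean $x'$ under the product measure $\Pr_\beta$ with density proportional to $e^{\beta F}$. We take $\beta=0$ if $x'=\E F$.

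Suppose first that $|\beta f_i|\ge1$ for at least $n/20$ indices. Under $\Pr_\beta$, each of these bits has relative entropy at least $1/10$ with respect to a uniform bit. Chernoff's bound gives $\Pr(F\ge x')\le e^{-n/200}$, and we are done because $x-1\ge x'$.

Otherwise, for each $\xi\not\equiv0$, at least $n/8-R-n/20\ge n/20$ indices $i\in T$ satisfy both $|\beta f_i|<1$ and $\dist(\xi a_i/U,\Z)\ge1/4$. For such an index and for $|\theta|\le1$, the angle $\theta f_i+2\pi\xi a_i/U$ is at distance at least $\pi/2-1$ from $2\pi\Z$. By independence,
\[
\bigl|\E_\beta\exp\bigl(\mathrm i\theta F+2\pi\mathrm i\xi Z/U\bigr)\bigr|\le e^{-\Omega(n)}\qquad(|\theta|\le1,\ \xi\not\equiv0),
\]
where the rate does not depend on $\varepsilon$. Consider the nonnegative function
\[
\varphi(u):=\frac{1-\cos u}{\pi u^2}=\frac1{2\pi}\int_{-1}^1(1-|\theta|)e^{\mathrm i\theta u}\,d\theta .
\]
Expanding the indicator of $Z=z$ in characters, we obtain for all $v\in\R$ and all $z$
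\begin{equation}\label{fourier}
U\,\E_\beta\bigl[\varphi(F-v)\mathbf 1_{Z=z}\bigr]=\E_\beta\,\varphi(F-v)+O(Ue^{-\Omega(n)}).
\end{equation}
For small $\varepsilon$, the error term is $o(1/n)$.

Let $\sigma\le\sqrt n$ be the larger of $1$ and the standard deviation of $F$ under $\Pr_\beta$. By the Berry--Esseen theorem, $F$ lies in any given unit interval with $\Pr_\beta$-probability $O(1/\sigma)$. Also $\Pr_\beta(|F-x'|\le40)=\Omega(1/\sigma)$, by Chebyshev's inequality if $\sigma\le20$ and by Berry--Esseen otherwise. Note that $\varphi\ge1/7$ on $[-1,1]$ and $\varphi(u)=O(1/(1+u^2))$. Hence the right-hand side of \eqref{fourier} is $O(1/\sigma)$ for every $v$, and it is $\Omega(1/\sigma)$ for some $v_0$ with $|v_0-x'|\le40$.

The upper bound gives $U\Pr_\beta(|F-v|\le1,\ Z=z)=O(1/\sigma)$ for all $v$ and $z$. So, in \eqref{fourier} for $v_0$ and $z'$, the event $|F-x'|>K$ contributes only $O(1/(K\sigma))$ to the left-hand side. For a large enough $K$, it follows that $U\Pr_\beta(|F-x'|\le K,\ Z=z')=\Omega(1/\sigma)$. Therefore
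\[
\Pr\nolimits_\beta(|F-x|\le1,\ Z=z)\le C\Pr\nolimits_\beta(|F-x'|\le K,\ Z=z').
\]
If $\beta>0$, then $F\ge x'+K$ on the first event and $F\le x'+K$ on the second. Thus the inequality also holds for the uniform measure. The lemma follows since $|x-x'|\le K+1$.
\end{proof}

\subsection{The growth of the layers}

The layers will grow in two ways. They will contain more and more random points, and these points will be translated by larger and larger sets $D_j$, which we now define.

For integers $u\ge0$, let $\psi(u):=\sum_{v=1}^{\min\{u,L\}}\lceil L/v^2\rceil\le3L$. For $0\le j\le\ell$, let
\[
D_j:=\Bigl\{\sum_w\pm\psi(u_w)\,w\ \Bigm|\ u_w\in\Z_{\ge0},\ \sum_wu_w\le j\Bigr\},
\]
where $w$ ranges over the rows of $W$ and the signs are arbitrary. We have $|D_j|\le2^n$, and every $d\in D_j$ satisfies $\|d\|_\infty\le96L$ and $a^\top d\equiv0\pmod U$.

Fix $f\in\R^n$ with $f_{(R)}>0$. Let $\gamma_1\ge\gamma_2\ge\cdots$ be the numbers $\lceil L/v^2\rceil\,|w^\top f|$, over all rows $w$ and all $1\le v\le L$, in sorted order. Since $\lceil L/v^2\rceil$ is nonincreasing in $v$, the greedy choice is optimal, and
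\begin{equation}\label{greedy}
\max_{d\in D_j}f^\top d=\gamma_1+\dots+\gamma_j .
\end{equation}
All fluctuations will be measured in units of
\[
\nu:=\gamma_\ell+Lf_{(R)} .
\]

\begin{lemma}\label{profile}
For every integer $s\ge0$ with $2^s\le\min\{L,R\}$, we have $Lf_{(R/2^s)}\le260^s\nu$.
\end{lemma}

\begin{proof}
The case $s=0$ is clear. Let $s\ge1$ and $r:=R/2^s$. The $r$ rows with largest $|w^\top f|$ and the values $v\le2^s$ show that $\gamma_\ell\ge\gamma_R\ge L4^{-s}(Wf)_{(r)}$. By Lemma~\ref{matrix} and induction, $Lf_{(r)}\le4^s\nu+256\cdot260^{s-1}\nu\le260^s\nu$.
\end{proof}

Let $Y$ be uniform on $\{0,\dots,L-1\}^n$, and define
\begin{gather*}
G(q):=\Pr(f^\top Y\ge q),\qquad G_z(q):=U\Pr(f^\top Y\ge q,\ a^\top Y\equiv z\bmod U),\\
Q(s):=\max\{q\mid G(q)\ge2^{-s}\}.
\end{gather*}
The next lemma describes these tails. Its proof uses Pinsker's inequality and the entropy inequalities $\sum_i\Ent(X_i\mid X_j,\,j\ne i)\le\Ent(X)\le\sum_i\Ent(X_i)$ (see \cite{CT06}).

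\begin{lemma}\label{tails}
The following hold.
\begin{enumerate}
\item[(i)] $Q(s+1)\le Q(s)+C\nu$ for all $s\ge\ell$.
\item[(ii)] $Q(s+2)\ge Q(s)+Lf_{(R)}/2$ for all $0\le s\le4\ell$.
\item[(iii)] $G_z(q)\le CG(q-C\nu)+e^{-n/300}$ and $G(q)\le CG_z(q-C\nu)+e^{-n/300}$ for all $q$ and $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii) we may reflect coordinates and assume $f\le0$. Given $q$ with $G(q)>0$, let $S$ be the set of grid points $y$ with $f^\top y\ge q$, and let $X$ be uniform on $S$. Then $\Ent(X)=n\ln L+\ln G(q)$.

(i) Let $\eta:=\ell/(4n)\ge\varepsilon/8$ and $\theta:=2\cdot260^{s_0}\nu$, where $s_0$ is a large constant. It suffices to show that $0<G(q)\le2^{-\ell}$ implies $G(q-\theta)>(1+\eta)G(q)$. Indeed, a bounded number of such steps from $q=Q(s+1)$ then raises $G$ to at least $2^{-s}$. Suppose instead that $G(q-\theta)\le(1+\eta)G(q)$.

Let $m_i$ be the number of points of $S$ on the line through $X$ in direction $i$. They form an initial segment of that line. Since $\E\ln m_i=\Ent(X_i\mid X_j,\,j\ne i)$, we have
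\begin{equation}\label{han}
\sum_i\E\ln(L/m_i)\ge\ell\ln2 .
\end{equation}
Let $h_i:=\min\{L,\lfloor\theta/|f_i|\rfloor\}$, with $h_i:=L$ if $f_i=0$. Extending each segment by up to $h_i$ grid points keeps $f^\top y\ge q-\theta$. Hence
\[
1+\eta\ge\E\,\frac{\min\{L,m_i+h_i\}}{m_i}\ge1+\frac{h_i}L\,\E\Bigl[\frac L{m_i}-1\Bigr].
\]
If $h_i\ge1$, Jensen's inequality gives $\E\ln(L/m_i)\le\eta+\ln(L/h_i)$. If $h_i=0$, then $|f_i|>\theta$, and we use $m_i\ge1$. In both cases, with $\ln^+:=\max\{\ln,0\}$,
\[
\E\ln(L/m_i)\le\eta+\min\{\ln L,\ \ln^+(2L|f_i|/\theta)\}.
\]
Rank the coordinates by decreasing $|f_i|$ and apply Lemma~\ref{profile}. The minimum vanishes for ranks at least $R$. For $2\le2^s\le\min\{L,R\}$, it is at most $\max\{s-s_0,0\}\ln260$ for the $R/2^s$ ranks in $[R/2^s,R/2^{s-1})$. At most $2R/L$ ranks remain. So the sum in \eqref{han} is at most
\[
\frac\ell4+2R\,2^{-s_0}\ln260+\frac{2R\ln L}{L}.
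\]
For large $s_0$ and $L$ this is at most $\ell/2$, which contradicts \eqref{han}.

(ii) Take $q=Q(s)$. Then $\sum_i(\ln L-\Ent(X_i))\le4\ell\ln2$. So one of the $R$ coordinates with largest $|f_i|$ has $\ln L-\Ent(X_i)\le(\ln2)/8$. By Pinsker's inequality, $X_i$ is within total variation distance $1/4$ of uniform. Thus at least a quarter of the points of $S$ have $y_i\ge L/2$. Subtracting $L/2$ from this coordinate shows that $G(q+Lf_{(R)}/2)\ge G(q)/4$.

(iii) Condition on $Y_i$ for the $R$ coordinates with largest $|f_i|$, and on $\lfloor Y_i/2\rfloor$ for the others. What remains are independent uniform bits, whose coefficients in $f^\top Y/\nu$ are at most $1$ in absolute value. Cover the possible values of $f^\top Y$ in $[q,\infty)$ by at most $n+1$ consecutive intervals of length $2\nu$. Apply Lemma~\ref{bits} to each of them, add up, and remove the conditioning. We obtain
\[
\Pr(f^\top Y\ge q,\ a^\top Y\equiv z)\le C\Pr(f^\top Y\ge q-C\nu,\ a^\top Y\equiv z')+(n+1)e^{-n/200}.
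\]
Summing over $z'$ gives the first inequality, and summing over $z$ gives the second.
\end{proof}

\subsection{The summands}

Let $p\le n/4$. A random \emph{summand of type $p$} is constructed as follows.
\begin{enumerate}
\item Draw $\zeta$ uniformly from $\{L,\dots,2L-1\}$, and let $z_j:=2^j\zeta$ for $j=0,\dots,\ell$.
\item For each $j$, draw $U4^{\ell+j}$ independent uniform points $Y\in\{0,\dots,L-1\}^n$. Keep those with $a^\top Y\equiv z_j\pmod U$.
\item For each point $Y$ kept for $j$ and each $d\in D_j$, let $x$ be the vector that agrees with $Y+d$ outside coordinate $p$ and satisfies $a^\top x=z_j$. These vectors form \emph{layer $j$}.
\end{enumerate}
The summand is the convex hull of its layers. Each vector $x$ is integral, because $a_p=U$ and $a^\top(Y+d)\equiv z_j\pmod U$. Since $z_j\le2LU$, we have
\begin{equation}\label{box}
|x_i|\le97L\quad\text{for }i\ne p,\qquad|x_p|\le97nL .
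\end{equation}

We call $c\in\R^n$ \emph{generic} if it is orthogonal to no nonzero integer vector. The key property of the construction is that $c$ almost determines the optimal layer.

\begin{lemma}\label{window}
There is a constant $\omega$ with the following property. For every generic $c$ and every type $p$, there is a set $I(c,p)$ of $\omega$ consecutive integers such that, with probability at least $0.99$, a summand of type $p$ has no empty layer and its $c$-maximal vertex lies in a layer $j\in I(c,p)$.
\end{lemma}

\begin{proof}
Let $t:=c_p/U$ and $f:=c-ta$. Then $f_p=0$, and all other entries of $f$ are nonzero. We use the notation of the previous subsection for this $f$, and we condition on $\zeta$. Let $M_j$ be the maximum of $f^\top Y$ over the points kept for $j$, with $M_j=-\infty$ if there is none. Let $q_j:=Q(2\ell+2j)$. By \eqref{greedy}, the maximum of $c^\top x$ over layer $j$ equals
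\[
V_j+(M_j-q_j),\qquad\text{where}\quad V_j:=tz_j+\gamma_1+\dots+\gamma_j+q_j .
\]

First, we bound the random term. By Lemma~\ref{tails}(i), we have $Q(2\ell+2j+u)\le q_j+Cu\nu$ for integers $u\ge0$, and $Q(2\ell+2j-u)\ge q_j-Cu\nu$ for $0\le u\le\ell$. Moreover,
\[
\Pr(M_j\ge q)\le4^{\ell+j}G_{z_j}(q),\qquad\Pr(M_j<q)\le\exp\bigl(-4^{\ell+j}G_{z_j}(q)\bigr).
\]
For small $\varepsilon$ we have $4^{2\ell}e^{-n/300}=o(1/n)$. So Lemma~\ref{tails}(iii) yields
\begin{align}
\Pr\bigl(M_j-q_j\ge C(u+1)\nu\bigr)&\le C2^{-u}+o(1/n)&&(u\ge0),\label{up}\\
\Pr\bigl(M_j-q_j\le-C(u+1)\nu\bigr)&\le\exp(-2^u/C)&&(0\le u\le\ell).\label{down}
\end{align}
Taking $u=\ell$ in \eqref{down}, we see that no layer is empty with probability $1-o(1)$.

Next, we study the sequence $V_j$. For $1\le j\le\ell$, we have $V_j-V_{j-1}=t2^{j-1}\zeta+\gamma_j+q_j-q_{j-1}$. By Lemma~\ref{tails}(i) and (ii), and since $\gamma_j\ge\gamma_\ell$, there is a constant $C_1$ with
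\[
\tfrac12(\gamma_j+\nu)\le\gamma_j+q_j-q_{j-1}\le C_1(\gamma_j+\nu).
\]
Let $\tau_j:=-t2^jL/(\gamma_j+\nu)$. If $t\ge0$, then every $\tau_j$ is nonpositive. If $t<0$, then $\tau_{j+1}\ge2\tau_j$, because $\gamma_j$ is nonincreasing.

Let $j_-$ be the largest $j\in\{1,\dots,\ell\}$ with $\tau_j\le1/4$, or $0$ if there is none. For a suitable constant $C_2$ and $j_+:=\min\{\ell,j_-+C_2\}$, we have $\tau_j\ge2C_1+2$ for all $j_+<j\le\ell$. These two indices do not depend on $\zeta$. As $L\le\zeta<2L$, we obtain
\[
V_j-V_{j-1}\ge\nu/4\quad\text{for }j\le j_-,\qquad V_j-V_{j-1}\le-\nu\quad\text{for }j>j_+ .
\]

Let $s_1$ be a large constant, and let $s\ge s_1$. Layer $j=j_--s$ can beat layer $j_-$ only if $M_{j_-}-q_{j_-}\le-s_1\nu/8$ or $M_j-q_j\ge s\nu/8$. By \eqref{down}, and by \eqref{up} summed over $s$, this happens for some $s\ge s_1$ with probability at most $0.004$. The same holds for the layers $j_++s$ and $j_+$. So any $\omega:=2s_1+C_2+1$ consecutive integers that contain $[j_--s_1,j_++s_1]$ will do.
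\end{proof}

A \emph{jump} of a summand is the difference of two points from different layers. Two summands \emph{clash} if a jump of one is parallel to a jump of the other.

\begin{lemma}\label{clash}
Two independent summands, of any types, clash with probability at most $(C/L)^n$.
\end{lemma}

\begin{proof}
Fix $e\in\Z^n$ and a type $p$. Choose two layers $j\ne j'$, vectors $d\in D_j$ and $d'\in D_{j'}$, and one draw for each of the two layers. There are at most $C^n$ such choices. For them to produce the jump $e$, we need $a^\top e=(2^j-2^{j'})\zeta$, which has probability at most $1/L$. We also need the difference of the two draws to take a prescribed value outside coordinate $p$. This is an independent event of probability at most $L^{-(n-1)}$. Hence $e$ is a jump with probability at most $(C/L)^n$.

It now suffices to show that there are at most $(CL)^n$ pairs $(e,e')$ of parallel possible jumps. Write $e=sv$ and $e'=s'v$, with $v$ primitive and $s,s'$ nonzero integers. By symmetry, assume $|s'|\le|s|$. By \eqref{box}, if $|s|>194L$, then $v$ is the $p$th unit vector up to sign, where $p$ is the type of the summand of $e$. This gives $O(n^2L^2)$ pairs. For each $s$ with $|s|\le194L$, there are at most $n(582L/|s|)^n$ choices of $v$ and $2|s|$ choices of $s'$. Summing over $s$ proves the claim.
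\end{proof}

\subsection{Length of simplex path}

We are ready to assemble the polytope.

\begin{proof}[Proof of Theorem~\ref{th2}]
Assume first that $n\ge n_0$, for a large constant $n_0$, and that $\lambda\ge2$. Let $L:=2\lceil K\lambda\rceil$ for a large constant $K$, and let $\mu:=\lfloor k/(250nL)\rfloor$. Then $\mu=\Theta(\lambda^n/n)$. Independently draw $\mu$ summands of each type $p\le n/4$.

There are at most $\min\{n\mu,\lambda^n\}$ summands. By Lemma~\ref{clash}, for large $K$ the expected number of clashing pairs is at most $n\mu(C\lambda/L)^n\le n\mu2^{-n}$. So, with probability $1-o(1)$, at most $\mu/100$ summands are involved in a clash.

The hyperplanes orthogonal to the nonzero integer vectors in $[-194nL,194nL]^n$ divide $\R^n$ into $\exp(O(n^2\log(nL)))$ open cells. By \eqref{box}, all cost vectors in a cell select the same vertex of each summand. Fix one generic $c$ in each cell. By Hoeffding's inequality, for given $c$ and $p$, the event in Lemma~\ref{window} holds for at least $0.9\mu$ summands of type $p$, except with probability $e^{-\mu/100}$. Since $\lambda\ge2$, we have $n^2\log(nL)=o(\mu)$. So, with probability $1-o(1)$, this holds for all cells and all types at once.

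Fix an outcome with both properties. Discard the summands that are involved in a clash or have an empty layer, and let $P$ be the Minkowski sum of the others. By \eqref{box}, each coordinate varies over $P$ by at most $194L\cdot n\mu/4+194nL\mu\le k$. Thus a translate of $P$ is a $[0,k]$-polytope.

Each vertex $v$ of $P$ is uniquely a sum of vertices of the summands, and so it assigns a layer to each summand. These assignments have two properties.
\begin{enumerate}
\item[(a)] For each vertex $v$ and type $p$, there is a set $I(v,p)$ of $\omega$ consecutive integers that contains the layers of at least $3\mu/4$ summands of type $p$. Indeed, the normal cone of $v$ meets one of the open cells.
\item[(b)] Along an edge of $P$, at most one summand changes layer. Indeed, the edge is a sum of vertices and edges of the summands, all these edges are parallel, and no two summands clash.
\end{enumerate}

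Consider any path from a vertex minimizing $a^\top x$ to a vertex maximizing $a^\top x$. All summands start in layer $0$ and end in layer $\ell$. Fix a type $p$. By (a) and (b), the sets $I(v,p)$ of consecutive vertices intersect. The first contains $0$, and the last contains $\ell$.

For $0\le i\le\ell/(2\omega)$, let $v_i$ be the first vertex on the path with $2\omega i\in I(v_i,p)$. These vertices appear in order, and their sets are disjoint. By (a), at least $\mu/2$ summands of type $p$ change layer between $v_i$ and $v_{i+1}$. Summing over $i$ and $p$, and using (b), the path has length at least
\[
\lfloor n/4\rfloor\cdot\lfloor\ell/(2\omega)\rfloor\cdot\mu/2=\Omega(n^2\mu)=\Omega(nk^{n/(n+1)}).
\]

It remains to remove our two assumptions. For each of the finitely many dimensions $2\le n<n_0$, the zonotopes of \cite{DPS20} have diameter $\Omega(k^{n/(n+1)})$.

Now let $n\ge n_0$ and $\lambda<2$. If $k<2^{n_0+1}$, the unit cube has diameter $n=\Omega(nk)$. Otherwise, let $n':=\lfloor\log_2k\rfloor-1$. Then $n_0\le n'<n$ and $2\le k^{1/(n'+1)}\le4$, so the construction above gives a $[0,k]$-polytope in $\R^{n'}$ of diameter $\Omega(n'k)$. Diameters add under Cartesian products. Hence the product of $\lfloor n/n'\rfloor$ copies, padded with zero coordinates, has diameter $\Omega(nk)$.
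\end{proof}

\end{document}
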